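\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\ee{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\d{\,\mathrm{d}}
\def\NN{{\mathcal N}}

\begin{document}

\centerline{\large\bf The Derrida--Retaux model: exact asymptotics}
\medskip
\centerline{\large\bf of the free energy and the critical window}
\bigskip

{\leftskip=1.5truecm \rightskip=1.5truecm \small
\noindent{\slshape\bfseries Summary.} We study the max-type recursion of Derrida and Retaux on the $m$-ary tree, slightly above its critical point. For integer-valued initial laws satisfying a fourth moment condition, we determine the free energy up to a factor $1+o(1)$. The essential singularity $\exp(-K(p-p_c)^{-1/2})$ is multiplied by a periodic amplitude and by a power $(p-p_c)^\gamma$, with the universal exponent $\gamma=\frac{\ee^2}{12}\frac{m+1}{m-1}\log m$. We also show that on a tree of height $n$ the transition takes place in a window of width $n^{-3}$. In this window, the value at the root converges without rescaling to a limit that does not depend on the initial law.
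\par}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $m\ge2$ be an integer, $p\in[0,1]$, and $Y_0$ a random variable with values in $\{1,2,\ldots\}$. Let $X_0$ have law $(1-p)\delta_0+pP_{Y_0}$, and define
\begin{equation}\label{iter}
X_{n+1}=(X_n^{(1)}+\cdots+X_n^{(m)}-1)^+,\qquad n\ge0,
\end{equation}
where the $X_n^{(i)}$ are independent and distributed as $X_n$. The {\it free energy} is the decreasing limit
$$F_\infty(p):=\lim_{n\to\infty}m^{-n}\,\E(X_n).$$
We write $F_\infty(\mu)$ for the same limit when the initial law is $\mu$.

This recursion appears in the work of Collet et al.~\cite{CEGM} on spin glasses. Derrida and Retaux~\cite{DR} proposed it as a model of depinning at strong disorder. The position of its transition is known.

\begin{theorem}\label{t:CEGM}
{\bf (Collet et al.~\cite{CEGM}.)} For any initial law on $\{0,1,2,\ldots\}$, we have $F_\infty>0$ if and only if $\E\{[(m-1)X_0-1]m^{X_0}\}\in(0,\infty]$.
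\end{theorem}

So the critical point is $p_c=1/(1+\E\{[(m-1)Y_0-1]m^{Y_0}\})$. The main question about the model is how $F_\infty$ vanishes there. Derrida and Retaux predicted that
\begin{equation}\label{DRconj}
\log F_\infty(p)\sim-K(p-p_c)^{-1/2},\qquad p\downarrow p_c .
\end{equation}
Chen et al.~\cite{CDHLS} recalled this conjecture and proved the estimates at $p=p_c$ from which we start. The exponent $\frac12$ was established in \cite{CDDHLS}, and the order $n^{-2}$ of $\P(X_n>0)$ at criticality in \cite{ACHS}. Sharper results are known for solvable variants, in continuous time \cite{HMP} and on geometric Galton--Watson trees \cite{AHM,Lyu}. According to Lyu~\cite{Lyu}, \eqref{DRconj} has recently been proved for integer-valued systems under moment assumptions (reference [12] there). We have not seen that work and use nothing from it.

All these results on the recursion \eqref{iter} leave $F_\infty(p)$ undetermined by a factor $\exp(o((p-p_c)^{-1/2}))$ or more. We find an asymptotic equivalent of $F_\infty(p)$ itself. We assume {\bf from now on} that
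\begin{equation}\label{hyp}
p_c<1,\qquad \E(Y_0^4\,m^{Y_0})<\infty .
\end{equation}
The first condition only excludes the case $m=2$, $Y_0=1$. Set
$$A:=\pi p_c\Big(\frac23\,\E\{Y_0(Y_0+1)[(m-1)Y_0-1]m^{Y_0}\}\Big)^{1/2},
\qquad \Gamma:=\frac{\ee^2}{6}\,\frac{m+1}{m-1}.$$

\begin{theorem}\label{t:F}
There exist a continuous $1$-periodic function $\Phi>0$, depending only on $m$, and a real number $\tau$, depending on $m$ and the law of $Y_0$, such that with
$$T(p):=\frac{A}{(p-p_c)^{1/2}}+\frac\Gamma2\log\frac1{p-p_c}+\tau,$$
we have
$$F_\infty(p)\sim\Phi(T(p))\,m^{-T(p)},\qquad p\downarrow p_c .$$
In particular,
$$F_\infty(p)\asymp(p-p_c)^{\gamma}\exp\Big(-\frac{A\log m}{(p-p_c)^{1/2}}\Big),
\qquad \gamma:=\frac{\ee^2}{12}\,\frac{m+1}{m-1}\,\log m .$$
\end{theorem}

Here $\asymp$ means that the ratio stays between two positive constants. For $m=2$ we get $\gamma=\frac14\ee^2\log2\approx1.28$. If moreover $Y_0=2$, then $p_c=\frac15$ and $A=\frac{4\pi}5$.

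The number $T(p)$ is the generation at which $X_n$ stops being typically zero. The next theorem describes this passage. The initial law affects it only through $T(p)$.

\begin{theorem}\label{t:window}
There is a family $(\mu_t)_{t\in\mathbb R}$ of laws on $\{0,1,2,\ldots\}$, depending only on $m$, with the following properties.

{\rm (i)} If $n\to\infty$ and $p\downarrow p_c$ with $n-T(p)\to t$, then $X_n$ converges to $\mu_t$ in law, with all its moments.

{\rm (ii)} The recursion \eqref{iter} maps $\mu_t$ to $\mu_{t+1}$. The family is stochastically non-decreasing and continuous in the Wasserstein distance $W_1$, and $F_\infty(\mu_t)>0$.

{\rm (iii)} We have $1-\mu_t(\{0\})\sim\frac{4}{(m-1)^2t^2}$ as $t\to-\infty$, and $-\log\mu_t(\{0\})\asymp m^t$ as $t\to\infty$.
\end{theorem}

This gives the limit law of the transition point of a finite sample. To each leaf $v$ of the $m$-ary tree of height $n$, attach the value $Y_v{\bf 1}_{\{U_v\le p\}}$. Here the $Y_v$ are copies of $Y_0$, the $U_v$ are uniform on $[0,1]$, and all are independent. Let $p_n^*$ be the least $p$ for which \eqref{iter} produces a positive value at the root.

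\begin{corollary}\label{c:sample}
We have
$$p_n^*=p_c+\frac{A^2}{n^2}+\frac{2A^2}{n^3}\Big(\Gamma\log\frac nA+\tau+\Xi_n\Big),$$
where $\Xi_n$ converges in law. The limit has the continuous distribution function $t\mapsto1-\mu_t(\{0\})$.
\end{corollary}

\noindent{\bf Remark.} (i) The exponent $\gamma$ cannot be read off from the solvable continuous-time model. There, at a non-trivial critical point, the prefactor of the essential singularity is constant \cite{HMP}.

(ii) We do not know whether $\Phi$ is non-constant, nor whether the fourth moment in \eqref{hyp} is necessary.\qed

\medskip

The proof compares the tails of $X_n$, over $N\approx T(p)$ generations, with an explicit orbit of a linear fractional recursion. This orbit is a discrete form of the trigonometric solution found in \cite{DR} for the continuous equation (see also \cite{CDDS}). The linearization around it can be solved, and a conserved quantity controls its most unstable direction. Relative to this orbit, the true system loses a time $\Gamma_-/n$ at step $n\ll N$, and a time $\Gamma_+/(N-n)$ when $N-n\ll N$, where
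\begin{equation}\label{Gammapm}
\kappa:=\frac{m+1}{m-1},\qquad\Gamma_-:=\frac\kappa2,\qquad
\Gamma_+:=\frac{(\ee^2-3)\kappa}6,\qquad \Gamma_-+\Gamma_+=\Gamma .
\end{equation}
The idea of matching an incoming and an outgoing time coordinate comes from the theory of parabolic implosion \cite{Dou}. For a one-dimensional map the two logarithmic delays cancel, whereas here they add up.

The remaining sections are:

$\bullet$ Section \ref{s:tails}: The recursion for the tails, its linearization, and two key propositions;

$\bullet$ Section \ref{s:window}: Proof of Theorem \ref{t:window};

$\bullet$ Section \ref{s:F}: Proofs of Theorem \ref{t:F} and Corollary \ref{c:sample};

$\bullet$ Sections \ref{s:crit} and \ref{s:passage}: Proofs of the two propositions.

\medskip

The letter $C$ denotes a constant that may change from line to line. In Lemmas \ref{l:linear}--\ref{l:unstable} and Sections \ref{ss:orbit}--\ref{ss:linear}, constants depend only on $m$. Elsewhere they may also depend on the law of $Y_0$ and on the limit $t$ in Proposition \ref{p:passage}.

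\section{Tails and their evolution}\label{s:tails}

\subsection{The recursion and a conserved quantity}

We identify a sequence $g$ with the series $\sum_kg(k)z^k$, so that products are convolutions. We write $g[z]$ for the value of the series at $z$, and
$$|g|:=\sum_k|g(k)|,\qquad\langle g,W\rangle:=\sum_kg(k)W(k),\qquad Sg:=\sum_{k\ge1}g(k+1)z^k.$$
Let $G_n(s):=\E(s^{X_n})$ and
$$a_n(k):=(m-1)^2m^{k-1}\,\P(X_n\ge k),\qquad k\ge1 .$$
Summation by parts gives
\begin{gather}
G_n(mz)=1+\frac{\beta a_n}{m-1},\qquad\hbox{where }\beta:=\frac{m-1/z}{m-1},\label{Ga}\\
\sum_kk\,a_n(k)=1+\E\{[(m-1)X_n-1]m^{X_n}\}.\label{first}
\end{gather}
Formula \eqref{Ga} also applies to the sum of $m$ copies of $X_n$, whose generating function is $G_n^m$. Therefore
\begin{equation}\label{rec}
a_{n+1}=S\NN(a_n)=z^{-1}\NN(a_n)-q_n,
\end{equation}
where $q_n:=\frac{(m-1)^2}m\,(1-\P(X_n=0)^m)$ and
$$\NN(a):=\frac1m\sum_{j=1}^m\binom mj\Big(\frac\beta{m-1}\Big)^{j-1}a^j
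=a+\frac\beta2a^2+\frac{m-2}{6(m-1)}\beta^2a^3+\cdots .$$

The critical manifold is invariant under \eqref{iter}. The next lemma gives a family of invariant manifolds on its supercritical side. For small $\omega>0$, put
$$\varphi:=\frac{2\omega}{m-1},\qquad
r:=\frac{\sin m\varphi}{m\sin\varphi}=1-\frac23\kappa\omega^2+O(\omega^4),\qquad
\Psi(k):=r^{k-1}\,\frac{\sin2\omega k}{\sin2\omega}.$$

\begin{lemma}\label{l:inv}
There is a continuous function $p(\omega)=p_c+(A\omega/\pi)^2+o(\omega^3)$ such that, for $p=p(\omega)$ and all $n\ge0$,
$$\langle a_n,\Psi\rangle=\frac{(m-1)^2\sin^2\varphi}{\sin^22\omega}=1+O(\omega^2).$$
\end{lemma}

\noindent{\it Proof.} Let $s:=mr\ee^{-2\ii\omega}$. Then $s\ee^{\ii m\varphi}=mr\ee^{\ii\varphi}$ and $(s-1)\ee^{\ii m\varphi}=\sin2\omega/\sin\varphi$. Multiplying the identity $sG_{n+1}(s)=G_n(s)^m+(s-1)G_n(0)^m$ by $\ee^{\ii m\varphi}$, we obtain
$$mr\,\ee^{\ii\varphi}G_{n+1}(s)=(\ee^{\ii\varphi}G_n(s))^m+\frac{\sin2\omega}{\sin\varphi}\,G_n(0)^m.$$
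So $\ee^{\ii\varphi}G_n(s)$ is real for all $n$ if it is real for $n=0$. By \eqref{Ga},
$$\ee^{\ii\varphi}G_n(s)=\ee^{\ii\varphi}+\frac{\sin2\omega}{(m-1)^2\sin\varphi}\sum_ka_n(k)r^{k-1}\ee^{-2\ii\omega k},$$
and the vanishing of the imaginary part is the stated identity.

With $\xi:=(m-1)Y_0-1$, the condition at $n=0$ is
$1/p=1+\E[(mr)^{Y_0}\sin(\xi\varphi)/\sin\varphi]$. This defines $p(\omega)$. Treating the cases $\omega Y_0\le1$ and $\omega Y_0>1$ separately, we find
$$r^{Y_0}\,\frac{\sin\xi\varphi}{\sin\varphi}=\xi-\frac23\,\omega^2Y_0(Y_0+1)\xi+O(\omega^3Y_0^4\min\{1,\omega Y_0\}).$$
The expansion of $p(\omega)$ follows from \eqref{hyp} and dominated convergence.\qed

\subsection{An explicit orbit}\label{ss:orbit}

Let $N$ be a large integer, $\nu:=\pi/N$ and $n_1:=\lfloor N/4\rfloor$. Define
$$\sigma_n:=\frac{\sin\nu n}{\sin\nu},\qquad c_n:=\frac{\cos\nu n}{\sigma_n},\qquad\rho_n:=\frac{\sigma_{n-1}}{\sigma_{n+1}},$$
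$$P_n:=\frac{\sigma_{n+1}-\sigma_{n-1}z}{\sigma_n}=(1-z)\cos\nu+c_n(1+z),\qquad
f_n:=\frac{4z}{\sigma_n\sigma_{n+1}P_n}.$$
Thus $f_n(k)=4\sigma_{n+1}^{-2}\rho_n^{k-1}$ and $\sigma_n\asymp\min\{n,N-n\}$. All estimates below are for times $n\in[20,N-20]$.

Let $\beta_0:=(1+1/z)/2$ and $\NN_0(a):=a/(1-\frac12\beta_0a)$. Since $c_n-c_{n+1}=1/(\sigma_n\sigma_{n+1})$, we have $1-\frac12\beta_0f_n=P_{n+1}/P_n$. Consequently,
\begin{equation}\label{frec}
f_{n+1}=S\NN_0(f_n)=z^{-1}\NN_0(f_n)-\frac4{\sigma_n\sigma_{n+2}}.
\end{equation}
The derivative of $S\NN_0$ at $f_n$ is the operator
$$L_ng:=S\big((P_n/P_{n+1})^2g\big).$$

We use the norms $\|g\|_n:=\sum_{k\ge0}|g(k)|w_n(k)$, with
$$w_n(k):=(1+k/n)^4\ \hbox{ if }n\le n_1,\qquad w_n(k):=\ee^{-3k/(N-n)}\ \hbox{ if }n>n_1 .$$
They are submultiplicative and non-increasing in $n$. Both $\rho_n$ and $\rho_{n+1}$ are at most $1-1/n$ if $n\le n_1$, and at most $\ee^{2.5/(N-n)}$ if $n>n_1$. Hence
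\begin{equation}\label{Pbound}
\|1/P_n\|_n+\|1/P_{n+1}\|_n\le C\sigma_n,\qquad\|(1-z)/P_n\|_n\le C .
\end{equation}
In particular, $\|f_n\|_n\le C\sigma_n^{-1}$ and $\|(1-z)f_n\|_n\le C\sigma_n^{-2}$.

The difference $g_n:=a_n-f_n$ satisfies
\begin{equation}\label{grec}
g_{n+1}=L_ng_n+\eta_n+Q_n(g_n),
\end{equation}
where $\eta_n:=S(\NN(f_n)-\NN_0(f_n))$ and $Q_n(g):=S(\NN(f_n+g)-\NN(f_n))-L_ng$. Note that
$$\beta-\beta_0=\frac\kappa2\Big(1-\frac1z\Big),\qquad\frac{m-2}{6(m-1)}-\frac14=-\frac\kappa{12}.$$
Therefore, in the norm $\|\cdot\|_{n+1}$,
\begin{equation}\label{eta}
\eta_n=S\Big(\frac\kappa4\Big(1-\frac1z\Big)f_n^2-\frac\kappa{12}f_n^3\Big)+O(\sigma_n^{-4})=O(\sigma_n^{-3}).
\end{equation}
Similarly, $\NN'(f_n+g)-(P_n/P_{n+1})^2=(\beta-\beta_0)f_n+O(\sigma_n^{-2}+\|g\|_n)$ for $\|g\|_n\le1$. So, when $\|g\|_n$ and $\|g'\|_n$ are at most $1$,
\begin{equation}\label{Q}
\|Q_n(g)-Q_n(g')\|_{n+1}\le C\big(\sigma_n^{-2}+\|g\|_n+\|g'\|_n\big)\|g-g'\|_n .
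\end{equation}

\subsection{The linearized recursion}\label{ss:linear}

For a bounded function $W$ on the non-negative integers, set
$$D_nW(k):=\frac{\sigma_{n+1}^2W(n+k-1)-2\sigma_{n+1}\sigma_{n-1}W(n+k)+\sigma_{n-1}^2W(n+k+1)}{\sigma_n^2}.$$
When $n>n_1$ we only pair sequences with functions $W$ that vanish beyond $N$, so all sums below converge. Writing $W_j:=W(n+k+j)$, we also have
\begin{multline}\label{Dexp}
D_nW(k)=(W_1-2W_0+W_{-1})\cos^2\nu\\
-2c_n(W_1-W_{-1})\cos\nu+c_n^2(W_1+2W_0+W_{-1}).
\end{multline}
By definition, $\langle g,D_nW\rangle=\langle z^{n-1}P_n^2g,W\rangle$. It follows that
\begin{equation}\label{cons}
\langle L_ng,D_{n+1}W\rangle=\langle g,D_nW\rangle\qquad\hbox{whenever }D_{n+1}W(0)=0 .
\end{equation}

The equations $D_nW(0)=0$, $1\le n<N$, have the two solutions
$$U(x):=\frac{\sin2\nu x}{\sin2\nu},\qquad V(x):=\frac{1-\cos2\nu x-x\tan\nu\,\sin2\nu x}{16\nu^4}.$$
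Indeed, let $u:=\sin^2\nu n$. For $W(x)=1$, $\ee^{2\ii\nu x}$ and $x\sin2\nu x$, the value of $uD_nW(0)$ is respectively $4(1-u)\sin^2\nu$, $\sin^22\nu$ and $-2(u-\sin^2\nu)\sin2\nu$. The second of these values also gives
\begin{equation}\label{DU}
D_nU(k)=4\sigma_n^{-2}\cos^2\nu\;U(k).
\end{equation}

We have $V(x-N)=V(x)+\zeta_NU(x)$, with $\zeta_N:=N\sin^2\nu/(8\nu^4)$. Define
$$V^+(x):=V(x-N){\bf 1}_{\{x\le N\}},\qquad V^-:=V^+-\zeta_NU,\qquad
\Theta_n^\pm(g):=\langle g,D_nV^\pm\rangle .$$
Thus $V^-=V$ on $[0,N]$. The functionals $\Theta_n^\pm$ measure the advance in time of $f_n+g$ over $f_n$. We use the sign $-$ for $n\le n_1$ and the sign $+$ for $n\ge n_1$.

To estimate them, let $v(x):=(1-\cos2x-x\sin2x)/16=x^4/24+O(x^6)$ and
$$v^+(x):=v(x-\pi){\bf 1}_{\{x\le\pi\}},\qquad v^-(x):=v^+(x)-\frac\pi{16}\sin2x,$$
$$H^\pm(\theta,x):=(v^\pm)''(x)-4\cot\theta\,(v^\pm)'(x)+4\cot^2\theta\;v^\pm(x).$$
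On $[0,\infty)$, the function $\nu^{-4}v^\pm(\nu x)$ is $C^3$ with fourth derivative $O(1)$. Its difference with $V^\pm$ is $C^1$ with second derivative $O(1)$. They vanish to orders four and two respectively, at $0$ for the sign $-$ and at $N$ for the sign $+$. So \eqref{Dexp} and Taylor's formula give
\begin{equation}\label{DV}
D_nV^\pm(k)=\nu^{-2}H^\pm(\nu n,\nu(n+k))+O(w_n(k))=O(\sigma_n^2w_n(k)).
\end{equation}

\begin{lemma}\label{l:linear}
Let $g_j$ and $h_j$ be any sequences supported on $\{k\ge1\}$, with finite norms, such that $g_{j+1}=L_jg_j+h_j$ for $i\le j<n$.

{\rm (i)} If $n\le n_1$, then
$$n^2\|g_n\|_n\le C\Big(n|\langle g_n,U\rangle|+|\Theta_n^-(g_n)|+i^2\|g_i\|_i+\sum_{j=i}^{n-1}j^2\|h_j\|_{j+1}\Big).$$

{\rm (ii)} If $n_1\le i<n$, then
$$\|g_n\|_n\le C\Big(\sigma_n^{-2}|\Theta_n^+(g_n)|+\|g_i\|_i+\sum_{j=i}^{n-1}\|h_j\|_{j+1}\Big).$$
\end{lemma}

\noindent{\it Proof.} Put $h_{i-1}:=g_i$ and $\widetilde g:=\sum_{j=i}^n(P_j/P_n)^2S^{n-j}h_{j-1}$. By \eqref{Pbound}, $\|P_j/P_n\|_n\le C(1+\sigma_n/\sigma_j)$. In case (i) we have $\|S^{n-j}h\|_n\le(j/n)^4\|h\|_j$. In case (ii) we have $\|S^{n-j}h\|_n\le\ee^3\|h\|_j$ and $\sigma_n\le C\sigma_j$. So $\|\widetilde g\|_n$ is at most $C\sum_j(j/n)^2\|h_{j-1}\|_j$ in case (i), and at most $C\sum_j\|h_{j-1}\|_j$ in case (ii).

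If $P$ is a polynomial of degree one, then $S^2(P^2Sh)=S^3(P^2h)$. Hence $S^2(P_{j+1}^2L_jg)=S^3(P_j^2g)$, and by iteration $S^2(P_n^2(g_n-\widetilde g))=0$. This means that
$$\widehat g:=g_n-\widetilde g=\frac{z(\alpha_0+\alpha_1(z-1))}{P_n^2}$$
for some real $\alpha_0,\alpha_1$. We have $\|\widehat g\|_n\le C(\sigma_n^2|\alpha_0|+\sigma_n|\alpha_1|)$ and
$$\langle\widehat g,D_nW\rangle=\alpha_0W(n)+\alpha_1(W(n+1)-W(n)).$$

We apply this to $V^\pm$ and to a function $\widetilde U$ that equals $U$ on $[0,n+1]$. The determinant of the resulting system for $(\alpha_0,\alpha_1)$ is $U(n)V(n+1)-U(n+1)V(n)$. The equations $D_nU(0)=D_nV(0)=0$ show that its ratio to $\sigma_n^2\sigma_{n+1}^2$ does not depend on $n$. At $n=1$ this ratio is $V(2)/\sigma_2^2$, which tends to $\frac18$ as $N\to\infty$. At the point $n$, the functions $U$ and $V^\pm$ are $O(\sigma_n)$ and $O(\sigma_n^4)$, and their increments are $O(1)$ and $O(\sigma_n^3)$. By Cramer's rule,
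$$\|\widehat g\|_n\le C\big(\sigma_n|\langle\widehat g,D_n\widetilde U\rangle|+\sigma_n^{-2}|\Theta_n^\pm(\widehat g)|\big).$$
Provided that $|D_n\widetilde U|\le Cw_n/\sigma_n$, this and \eqref{DV} yield
\begin{equation}\label{cramer}
\|g_n\|_n\le C\big(\sigma_n|\langle g_n,D_n\widetilde U\rangle|+\sigma_n^{-2}|\Theta_n^\pm(g_n)|+\|\widetilde g\|_n\big).
\end{equation}

For (i), take $\widetilde U=U$, and use \eqref{DU} and $|U(k)|\le k$.

For (ii), take $\widetilde U(x):=U(x)\chi(\frac{N-x}{N-n})$, where $\chi$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac12,\infty)$. Let $i\le j\le n$. Since $|U(x)|\le|N-x|$, on $[j,\infty)$ the function $\widetilde U$ is $O(\sigma_j)$, with first differences $O(1)$ and second differences $O(1/\sigma_n)$. It vanishes beyond $N$. So \eqref{Dexp} gives $|D_j\widetilde U|\le Cw_j/\sigma_n$. Also $D_j\widetilde U(0)=0$. By \eqref{cons},
$$\sigma_n|\langle g_n,D_n\widetilde U\rangle|\le\sigma_n\sum_{j=i}^n|\langle h_{j-1},D_j\widetilde U\rangle|\le C\sum_{j=i}^n\|h_{j-1}\|_j .$$
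We conclude by \eqref{cramer}.\qed

\subsection{Entrance and exit}

The first proposition says that the critical system approaches the explicit orbit. The limit is the one predicted in \cite{DR}. We prove it because we need convergence in a strong norm.

\begin{proposition}\label{p:crit}
If $p=p_c$, then
$$n\sum_{k\ge1}(1+k/n)^4\,\big|a_n(k)-4n^{-2}\ee^{-2k/n}\big|\to0,\qquad n\to\infty .$$
\end{proposition}

The second follows a nearly critical system until a bounded number of generations before $N$.

\begin{proposition}\label{p:passage}
There is a real number $\tau_0$, depending only on $m$ and the law of $Y_0$, with the following property. Let $N\to\infty$ along a sequence, and let $\omega=\omega_N$ satisfy
\begin{equation}\label{tuning}
N-\frac\pi\omega-\Gamma\log N\to t\in\mathbb R .
\end{equation}
Take $p=p(\omega)$ and $g_n=a_n-f_n$. Then, for all large integers $y$,
\begin{gather*}
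\limsup_{N\to\infty}\|g_{N-y}\|_{N-y}\le C\,\frac{\log y}{y^2},\\
\limsup_{N\to\infty}\big|\Theta_{N-y}^+(g_{N-y})-\Gamma_+\log y-t-\tau_0\big|\le C\,\frac{\log^2y}y .
\end{gather*}
\end{proposition}

We first deduce the theorems, and return to the propositions in Sections \ref{s:crit} and \ref{s:passage}.

\section{Proof of Theorem \ref{t:window}}\label{s:window}

Fix $y\ge20$ and let $N\to\infty$. The weight $w_{N-y}(k)=\ee^{-3k/y}$ does not depend on $N$. The objects $f$, $\eta$, $L$, $Q$ and $\Theta^+$ with index $N-y$ converge in the corresponding norms. We give their limits the index $-y$. For instance,
$$f_{-y}(k)=\frac4{(y-1)^2}\Big(\frac{y+1}{y-1}\Big)^{k-1},$$
and $\Theta^+_{-y}(g)$ involves only $g(1),\ldots,g(y)$. The relations \eqref{frec} and \eqref{grec}--\eqref{Q} pass to the limit. So do the identity $\Theta_{n+1}^+(L_ng)=\Theta_n^+(g)$, the bound $|\Theta^+_{-y}(g)|\le Cy^2\|g\|_{-y}$, and Lemma \ref{l:linear}(ii).

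Say that a solution $(\bar a_n)_{n\in\mathbb Z}$ of $\bar a_{n+1}=S\NN(\bar a_n)$ has {\it type} $s\in\mathbb R$ if, as $y\to\infty$,
\begin{equation}\label{type}
\|\bar a_{-y}-f_{-y}\|_{-y}=O(y^{-2}\log y),\qquad
\Theta_{-y}^+(\bar a_{-y}-f_{-y})-\Gamma_+\log y\to s .
\end{equation}
This notion involves only $m$.

\medskip
\noindent{\it Uniqueness.} Let $\delta_n$ be the difference of two solutions of the same type, and put $\varepsilon_y:=y^2\|\delta_{-y}\|_{-y}=O(\log y)$. By \eqref{Q}, $\delta_{n+1}=L_n\delta_n+h_n$, with $\|h_{-y}\|_{-y+1}\le C\varepsilon_yy^{-4}\log y$ for large $y$. Since $\Theta^+_{-y}(\delta_{-y})\to0$, summing the increments of this quantity gives
$$|\Theta_{-y}^+(\delta_{-y})|\le C\sum_{j>y}\varepsilon_j\,\frac{\log j}{j^2}.$$
Lemma \ref{l:linear}(ii) with $i\to-\infty$ then yields $\varepsilon_y\le C\sum_{j>y}\varepsilon_jj^{-2}\log j$. This shows first that $(\varepsilon_y)$ is bounded, and then that $\sup_{j\ge y}\varepsilon_j\le\frac12\sup_{j\ge y}\varepsilon_j$ for large $y$. So the two solutions coincide.

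\medskip
\noindent{\it Proof of (i).} Place ourselves in the setting of Proposition \ref{p:passage}. Every subsequence has a further subsequence along which $a_{N+n}(k)$ converges for all $n\in\mathbb Z$ and $k\ge1$. The limit solves the recursion, because each coefficient of $S\NN(a)$ is a polynomial in finitely many coefficients of $a$. By the proposition and Fatou's lemma, it has type $s=t+\tau_0$. By uniqueness, the whole sequence converges.

For large fixed $y$, the norm $\|a_{N-y}\|_{N-y}$ is bounded in $N$, and $m\ee^{-3/y}>1$. So $X_{N-y}$ has exponential tails, uniformly in $N$. The same holds for $X_N$, which is dominated by a sum of $m^y$ copies of $X_{N-y}$. Thus $X_N$ converges in law, with all its moments, to a law $\mu_s$ that depends only on $m$ and $s$. Every real $s$ is obtained by a suitable choice of $\omega_N$.

Now set $\tau:=\Gamma\log A-\tau_0$. By Lemma \ref{l:inv}, every $p$ slightly above $p_c$ equals $p(\omega)$ for some small $\omega$, and $\pi/\omega=A(p-p_c)^{-1/2}+o(1)$. If $N-T(p)\to s$, then $\log N=\log A-\frac12\log(p-p_c)+o(1)$. So \eqref{tuning} holds with $t=s-\tau_0$, and (i) follows.

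\medskip
\noindent{\it Proof of (ii).} Applying (i) at times $n$ and $n+1$ shows that \eqref{iter} maps $\mu_t$ to $\mu_{t+1}$. Monotonicity holds because $X_n$ is stochastically non-decreasing in $p$, while $T$ is decreasing.

Let $t_j\to t$. By (i), we can choose $n_j\to\infty$ and $p_j$ with $n_j-T(p_j)=t_j$, such that the corresponding law of $X_{n_j}$ is within $1/j$ of $\mu_{t_j}$ in $W_1$. By (i) again, these laws tend to $\mu_t$. This proves continuity.

Let $\bar a$ be the solution of type $t$, so that $\bar a_n$ corresponds to $\mu_{t+n}$. By \eqref{type},
$$\sum_{k\le y}k\,\bar a_{-y}(k)\to4\int_0^1x\,\ee^{2x}\d x=\ee^2+1>1,\qquad y\to\infty.$$
By \eqref{first} and Theorem \ref{t:CEGM}, $F_\infty(\mu_{t-y})>0$ for large $y$. Hence $F_\infty(\mu_t)=m^yF_\infty(\mu_{t-y})>0$.

\medskip
\noindent{\it Proof of (iii).} Let $\bar a$ have type $0$. Put $\bar g_n:=\bar a_n-f_n$ and $\bar q_n:=\frac{(m-1)^2}m(1-\mu_n(\{0\})^m)$. Evaluate \eqref{rec} and \eqref{frec} at $z=\ee^{-4/y}$ and subtract. For $-2y\le n\le-y$, this gives
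$$\bar q_n-4n^{-2}=\bar g_n[z]-\bar g_{n+1}[z]+O(y^{-3}\log y).$$
So the sum of $\bar q_n-4n^{-2}$ over any subinterval of $[-2y,-y]$ is $O(y^{-2}\log y)$. As $\bar q_n$ is monotone, it follows that $\bar q_n\sim4n^{-2}$ when $n\to-\infty$. Monotonicity in $t$ gives the first assertion.

For the second, $\mu_{t+1}(\{0\})\ge\mu_t(\{0\})^m$ gives $-\log\mu_t(\{0\})\le Cm^t$. Conversely, since $F_\infty(\mu_0)>0$, some $\mu_{t_0}$ has mean larger than $\frac1{m-1}$. A variable of law $\mu_{t_0+n}$ dominates a sum of $m^n$ independent copies of $Z-\frac1{m-1}$, where $Z$ has law $\mu_{t_0}$. Chernoff's bound gives $\mu_{t_0+n}(\{0\})\le\exp(-m^n/C)$.\qed

\section{Proofs of Theorem \ref{t:F} and Corollary \ref{c:sample}}\label{s:F}

Each step of \eqref{iter} multiplies $W_1$-distances by at most $m$. So $\mu\mapsto F_\infty(\mu)$ is $1$-Lipschitz for $W_1$. By Theorem \ref{t:window}(ii), the function
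$$\Phi(t):=m^tF_\infty(\mu_{-t})$$
is continuous, positive and $1$-periodic.

Let $p\downarrow p_c$ and $n:=\lfloor T(p)\rfloor$. Passing to a subsequence, we may assume that $n-T(p)\to t$. The free energy of the law of $X_n$ is $m^nF_\infty(p)$, and it tends to $F_\infty(\mu_t)$ by Theorem \ref{t:window}(i). Thus $m^{T(p)}F_\infty(p)\to\Phi(-t)$. Also $\Phi(T(p))=\Phi(T(p)-n)\to\Phi(-t)$. This proves Theorem \ref{t:F}.

For the corollary, take $p=p_c+A^2n^{-2}+2A^2n^{-3}(\Gamma\log(n/A)+\tau+t)$. Then $n-T(p)\to t$, so $\P(\Xi_n\le t)=\P(X_n>0)\to1-\mu_t(\{0\})$. The limit is a continuous distribution function by Theorem \ref{t:window}(ii) and (iii).\qed

\section{Proof of Proposition \ref{p:crit}}\label{s:crit}

In this section $p=p_c$. Let $b_n:=\prod_{i<n}G_i(m)^{m-1}$, and note that $|a_n|=(m-1)(G_n(m)-1)$. We use the following facts from \cite{CDHLS}, valid for $n\ge1$ when $\E(X_0^3m^{X_0})<\infty$:
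\begin{equation}\label{known}
\sum_kk\,a_n(k)=1,\qquad|a_n|\le\frac Cn,\qquad b_n\asymp n^2,\qquad\E(X_n^3m^{X_n})\le Cn^2 .
\end{equation}
The first is the invariance of the critical manifold. The others are given there in Theorem 3, in Propositions 1 and 2, and in the proof of Proposition 2. Let $h^{(n)}_t(x):=n^2a_{\lfloor nt\rfloor}(\lceil nx\rceil)$. We must show that $h_1^{(n)}(x)\to4\ee^{-2x}$ in ${\mathcal L}:=L^1(\mathbb R_+,(1+x)^4\d x)$.

\subsection{Compactness}

For $\ell\ge1$, let $\phi_j(x):=x^j\min\{1,x/\ell\}$. The mean value theorem, applied from the largest $x_i$, gives
$$\phi_4(x_1+\cdots+x_m)\le\sum_i\phi_4(x_i)+C\sum_{i\ne j}\phi_3(x_i)x_j .$$
Since $\E(X_nm^{X_n})=G_n(m)/(m-1)$, it follows that
$$\frac{\E[\phi_4(X_{n+1})m^{X_{n+1}}]}{b_{n+1}}\le
\frac{\E[\phi_4(X_n)m^{X_n}]}{b_n}+C\,\frac{\E[\phi_3(X_n)m^{X_n}]}{b_n}.$$
With $\ell=1$, \eqref{hyp} and \eqref{known} give $\E(X_n^4m^{X_n})\le Cn^3$. For general $\ell$, the bound $\phi_3(x)\le x^4/\ell$ then gives $\E[\phi_4(X_n)m^{X_n}]\le C(n^2+n^4/\ell)$. Hence
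\begin{equation}\label{UI}
\sum_kk^4a_n(k)\le Cn^3,\qquad\sum_{k\ge\ell}k^4a_n(k)\le C(n^2+n^4/\ell).
\end{equation}

Next, \eqref{rec} at $z=1$ gives $0\le q_i=|a_i|-|a_{i+1}|+O(i^{-2})$, so $\sum_{i\ge j}q_i\le C/j$. Put $\widetilde a_i:=z^ia_i$. Then
$$\widetilde a_{i+1}-\widetilde a_i=z^i(\NN(a_i)-a_i)-q_iz^{i+1},
\qquad\hbox{so}\quad\sum_{i\ge j}|\widetilde a_{i+1}-\widetilde a_i|\le\frac Cj .$$
Let $j\le n/2$, and sum the identity from $j$ to $n-1$. Up to an error $O(j^{-2})$ in the norm $|\cdot|$, the series $a_n$ is the part with positive powers of
$$z^{j-n}a_j+\tfrac12\beta z^{-n}B,\qquad B:=\sum_{i=j}^{n-1}z^{-i}\,\widetilde a_i^{\,2}.$$
By \eqref{UI}, the first term contributes at most $Cj^3/n^4$. Summation by parts gives
$$|(1-z)B|\le Cj^{-2}+\sum_{i\ge j}|\widetilde a_{i+1}^{\,2}-\widetilde a_i^{\,2}|\le Cj^{-2}.$$
Take $j=\lfloor\delta n\rfloor$. Then $h_1^{(n)}$ is within $C\delta^3+o(1)$, in $L^1$, of a function with total variation at most $C\delta^{-2}$. By Helly's theorem and \eqref{UI}, $(h_1^{(n)})_n$ is relatively compact in ${\mathcal L}$. By scaling, so is $(h_t^{(n)})_n$ for each $t>0$.

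\subsection{Identification of the limit}

For $\mathrm{Re}\,\lambda\ge0$ and $i=\lfloor nt\rfloor$, put $M^{(n)}:=n|a_i|$ and $u^{(n)}:=\lambda+n(a_i[\ee^{-\lambda/n}]-|a_i|)$. By \eqref{rec}, when $i$ increases by one, $u^{(n)}$ increases by
$$\frac1n\Big(M^{(n)}u^{(n)}+\frac{(u^{(n)})^2-\lambda^2}2\Big)+O(n^{-2}),$$
locally uniformly in $t>0$. From any subsequence, extract one along which $h_t^{(n)}$ converges in ${\mathcal L}$ for all rational $t>0$. The functions $t\mapsto u^{(n)}$ are asymptotically equicontinuous, so they converge for all $t>0$. Their limits determine any limit point of $h^{(n)}_t$. Hence $h_t^{(n)}\to h_t$ in ${\mathcal L}$ for every $t>0$, and $\int xh_t=1$. The functions
$$M(t):=\int_0^\infty h_t(x)\d x,\qquad u(t,\lambda):=\int_0^\infty(\ee^{-\lambda x}-1+\lambda x)h_t(x)\d x$$
satisfy $u'=Mu+\frac12(u^2-\lambda^2)$ in integrated form, the prime denoting $\partial_t$. By \eqref{known}, \eqref{UI} and H\"older's inequality,
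$$\int_0^\infty x^jh_t(x)\d x\le Ct^{j-1}\quad(0\le j\le4),\qquad b(t):=\exp\int_1^tM\asymp t^2 .$$

We linearize this Riccati equation, as is done for self-similar solutions in \cite{CDDS}. We then use an entire function argument in the spirit of Bennewitz~\cite{Ben}. The function $\psi(t,\lambda):=\exp(-\frac12\int_0^tu(s,\lambda)\d s)$ solves
\begin{equation}\label{SL}
\psi''=M\psi'+\tfrac14\lambda^2\psi,\qquad\hbox{that is,}\quad(\psi'/b)'=\tfrac14\lambda^2\psi/b .
\end{equation}
For imaginary $\lambda$, so does $\Delta(t,\lambda):=\psi(t,\lambda)-\psi(t,-\lambda)$. As $t\to0$, we have $u=O(t)$ and
\begin{equation}\label{odd}
u(t,\lambda)-u(t,-\lambda)=-\frac{\lambda^3}3\int x^3h_t+O(t^3).
\end{equation}
So $\Delta=O(t^3)$ and $\Delta'=\frac16\lambda^3\int x^3h_t+O(t^3)$. By \eqref{SL}, $\Delta'/b$ has a limit at $t=0$. Therefore $\alpha:=\lim_{t\to0}\int x^3h_t/(6b(t))$ exists, and
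$$\Delta(t,\lambda)=\int_0^tb(s)\Big(\alpha\lambda^3+\frac{\lambda^2}4\int_0^s\frac{\Delta(x,\lambda)}{b(x)}\d x\Big)\d s .$$

For $j\ge3$, the linear part of this equation maps $t^j$ to a function bounded by $C|\lambda|^2t^{j+2}/j^2$. So for every complex $\lambda$ the equation has a unique solution that is $O(t^3)$ at $0$, and this solution is entire in $\lambda$. At $t=1/|\lambda|$ it satisfies $|\Delta|\le C$ and $|\Delta'|\le C|\lambda|$. For later times, we apply Gronwall's lemma to
$$(\Delta'\pm\tfrac12\lambda\Delta)'=\pm\tfrac12\lambda(\Delta'\pm\tfrac12\lambda\Delta)+M\Delta',$$
using $M(t)\le C/t$. We obtain $|\Delta(t,\lambda)|\le C(|\lambda|t)^C\ee^{t|\mathrm{Re}\,\lambda|/2}$ for $|\lambda|t\ge1$.

Fix $t>0$ and let ${\mathcal E}(\lambda):=\ee^{\lambda t/2}\psi(t,\lambda)$. This function is holomorphic in the right half-plane and continuous up to the boundary. It grows at most polynomially, because $|\lambda-u(s,\lambda)|\le\min\{|\lambda|,C/s\}$. On the imaginary axis,
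$${\mathcal E}(\lambda)=\ee^{\lambda t}{\mathcal E}(-\lambda)+\ee^{\lambda t/2}\Delta(t,\lambda).$$
The right-hand side is holomorphic and of polynomial growth in the left half-plane. By the theorems of Morera and Liouville, ${\mathcal E}$ is a polynomial.

By \eqref{SL}, the Wronskian of $\psi(\cdot,\lambda)$ and $\psi(\cdot,-\lambda)$ is a constant multiple of $b$. Computing the constant at $t=0$ by \eqref{odd}, we get
$${\mathcal E}(\lambda){\mathcal E}(-\lambda)\,(u(t,\lambda)-u(t,-\lambda))=-2\alpha b(t)\lambda^3,\qquad\lambda\in\ii\mathbb R .$$
The last factor on the left is $2\lambda+O(1)$ as $|\lambda|\to\infty$. So ${\mathcal E}$ has degree at most one. Since $u=O(\lambda^2)$ near $\lambda=0$, we have ${\mathcal E}(\lambda)=1+\lambda t/2$. Differentiating $\log{\mathcal E}$ in $t$ gives
$$\int_0^\infty(1-\ee^{-\lambda x})h_t(x)\d x=\frac{2\lambda}{2+\lambda t}.$$
Thus $h_t(x)=4t^{-2}\ee^{-2x/t}$, whatever the subsequence.\qed

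\section{Proof of Proposition \ref{p:passage}}\label{s:passage}

\subsection{The two delays}

The advance in time produced at step $n$ by the error $\eta$ is $d_n:=\Theta_n^\pm(\eta_{n-1})$, with the sign $-$ for $n\le n_1$ and $+$ for $n>n_1$.

\begin{lemma}\label{l:drift}
There are continuous functions $J^-$ on $(0,\frac\pi4]$ and $J^+$ on $[\frac\pi4,\pi)$, depending only on $m$, such that $d_n=\nu J^\pm(\nu n)+O(\sigma_n^{-2})$ and
$$J^-(\theta)=-\frac{\Gamma_-}\theta+O(1),\qquad J^+(\theta)=-\frac{\Gamma_+}{\pi-\theta}+O(1).$$
\end{lemma}

\noindent{\it Proof.} Let $\theta:=\nu n$ and $\rho:=\rho_{n-1}=1-2\sigma_n^{-1}\cos\theta+O(\sigma_n^{-2})$. The $k$-th coefficients of $(1-1/z)f_{n-1}^2$ and of $f_{n-1}^3$ are
$$-16\sigma_n^{-4}(1-k(1-\rho))\rho^{k-2}\qquad\hbox{and}\qquad32\sigma_n^{-6}(k-1)(k-2)\rho^{k-3}.$$
So by \eqref{eta}, up to an error $O(\sigma_n^{-4})$ in $\|\cdot\|_n$,
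$$\eta_{n-1}(k)=-\frac{4\kappa}{\sigma_n^4}\Big(1-2\xi\cos\theta+\frac23\xi^2\Big)\ee^{-2\xi\cos\theta},\qquad\xi:=\frac k{\sigma_n}.$$
We pair this with \eqref{DV} and replace the Riemann sum, of mesh $1/\sigma_n$, by an integral. This gives the formula for $d_n$, with
$$J^\pm(\theta):=-\frac{4\kappa}{\sin^3\theta}\int_0^\infty\Big(1-2\xi\cos\theta+\frac23\xi^2\Big)\ee^{-2\xi\cos\theta}H^\pm(\theta,\theta+\xi\sin\theta)\d\xi .$$
For the sign $+$, the integrand vanishes when $\xi>(\pi-\theta)/\sin\theta$.

Let $\Pi(x):=x^4-4x^3+3x^2$. From $v(x)=x^4/24+O(x^6)$ we get, as $\varepsilon\to0$,
\begin{align*}
H^-(\varepsilon,\varepsilon+\xi\sin\varepsilon)&=\tfrac16\varepsilon^2\,\Pi(1+\xi)+O(\varepsilon^4(1+\xi)^6),\\
H^+(\pi-\varepsilon,\pi-\varepsilon+\xi\sin\varepsilon)&=\tfrac16\varepsilon^2\,\Pi(1-\xi){\bf 1}_{\{\xi\le1\}}+O(\varepsilon^4).
\end{align*}
Put $I(\xi):=(1-2\xi+\frac23\xi^2)\,\ee^{-2\xi}\,\Pi(1+\xi)$. Changing $\xi$ into $-\xi$ for the sign $+$, we find
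$$J^-(\varepsilon)=-\frac{2\kappa}{3\varepsilon}\int_0^\infty I+O(\varepsilon),\qquad
J^+(\pi-\varepsilon)=-\frac{2\kappa}{3\varepsilon}\int_{-1}^0I+O(\varepsilon).$$
A primitive of $I$ is
$$-\ee^{-2\xi}\Big(\frac13\xi^6-\frac12\xi^4+\frac43\xi^3+\frac52\xi^2+\frac32\xi+\frac34\Big).$$
So the two integrals equal $\frac34$ and $\frac14(\ee^2-3)$, in agreement with \eqref{Gammapm}.\qed

\medskip

By the lemma, there are constants $C_\pm$ depending only on $m$ such that, for fixed $n$ and $y$ and as $N\to\infty$,
\begin{align}
\sum_{j=n+1}^{n_1}d_j&=-\Gamma_-\log\frac Nn+C_-+O(1/n)+o(1),\label{sumin}\\
\sum_{j=n_1+1}^{N-y}d_j&=-\Gamma_+\log\frac Ny+C_++O(1/y)+o(1).\label{sumout}
\end{align}
Moreover, the second sum is $-\Gamma_+\log(N/y)+O(1)$ uniformly in $20\le y\le N-n_1$.

\subsection{The unstable direction}

From now on we assume \eqref{tuning}, and $g_n=a_n-f_n$. For large $N$ we then have $|\omega-\nu|\le2\pi\Gamma N^{-2}\log N$. Put
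$$R_n:=\sigma_n^2\|g_n\|_n,$$
which is finite by \eqref{hyp}.

\begin{lemma}\label{l:unstable}
For $n\le n_1$,
$$\langle g_n,U\rangle=\sigma_n^2(\omega^2-\nu^2)+\frac23\kappa\nu^2\sigma_n\cos\nu n
+O\Big(\frac{(R_n+\log N)\log N}{N^2}\Big).$$
\end{lemma}

\noindent{\it Proof.} We have $\langle f_n,\Psi\rangle=4\sigma_{n+1}^{-2}/(1-2r\rho_n\cos2\omega+r^2\rho_n^2)$. Using $\sigma_{n+1}-\sigma_{n-1}=2\cos\nu n$ and $\sigma_{n+1}\sigma_{n-1}=\sigma_n^2-1$, we obtain
\begin{align*}
\frac1{\langle f_n,\Psi\rangle}&=\Big(\cos\nu n+\frac{1-r}2\sigma_{n-1}\Big)^2+r(\sigma_n^2-1)\sin^2\omega\\
&=1+\sigma_n^2(\omega^2-\nu^2)+\frac23\kappa\nu^2\sigma_n\cos\nu n+O(N^{-2}\log N).
\end{align*}
The two middle terms are $O(N^{-1}\log N)$. By Lemma \ref{l:inv}, their sum equals $\langle g_n,\Psi\rangle+O(N^{-2}\log^2N)$.

Finally, $\sin(2\omega k)/\sin2\omega$ is a sum of $k$ terms $\ee^{2\ii\omega l}$ with $|l|<k$, and $1-r^{k-1}\le Ck\omega^2$. So $|U(k)-\Psi(k)|\le Ck^2N^{-2}\log N$, and $|\langle g_n,U-\Psi\rangle|\le CR_nN^{-2}\log N$.\qed

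\subsection{Following the orbit}

Write $\Theta_n^\pm$ for $\Theta_n^\pm(g_n)$, so that $|\Theta_n^\pm|\le CR_n$. Whenever $R_j\le\sigma_j$, the relations \eqref{grec}--\eqref{Q}, \eqref{cons} and \eqref{DV} give
\begin{gather}
\|\eta_j+Q_j(g_j)\|_{j+1}\le C(\sigma_j^{-3}+\sigma_j^{-4}R_j^2),\label{force}\\
\Theta^\pm_{j+1}-\Theta^\pm_j=d_{j+1}+O\big(\sigma_j^{-2}(1+R_j^2)\big),\label{step}
\end{gather}
with constants depending only on $m$.

\medskip
\noindent{\it Step 1: up to time $n_1$.} Let $20\le n_0\le n\le n_1$, and suppose that $R_j\le\sigma_j$ for $n_0\le j<n$. By \eqref{step} and Lemma \ref{l:drift},
$$|\Theta_n^-|\le C\Big(R_{n_0}+\log n+\sum_{j=n_0}^{n-1}\frac{R_j^2}{j^2}\Big).$$
Since $\frac nN\log N\le\log n$, Lemma \ref{l:unstable} gives $n|\langle g_n,U\rangle|\le C\log n+CR_nN^{-1}\log N$. We insert these bounds and \eqref{force} into Lemma \ref{l:linear}(i). For large $N$ the term in $R_n$ is absorbed on the left, and
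\begin{equation}\label{boot}
R_n\le C_1\Big(R_{n_0}+\log n+\sum_{j=n_0}^{n-1}\frac{R_j^2}{j^2}\Big),
\end{equation}
where $C_1\ge1$ depends only on $m$.

For fixed $n_0$ and $N\to\infty$, the sequence $a_{n_0}$ converges in $\|\cdot\|_{n_0}$ to its value at $p_c$. Likewise $f_{n_0}$ converges to the sequence $4(n_0+1)^{-2}(\frac{n_0-1}{n_0+1})^{k-1}$. So Proposition \ref{p:crit} shows that $\lim_NR_{n_0}=o(n_0)$. Given $\delta>0$, we can therefore fix $n_0$ such that $B:=R_{n_0}+\log n_0\le\delta n_0$ for all large $N$.

Suppose that $R_j\le2C_1(R_{n_0}+\log j)$ for $n_0\le j<n$. If $\delta$ is small enough in terms of $m$, then $R_j\le2C_1\delta j\le\sigma_j$, and
$$\sum_{j=n_0}^{n-1}\frac{R_j^2}{j^2}\le4C_1^2\sum_{j\ge n_0}\frac{(B+\log(j/n_0))^2}{j^2}\le\frac{CB^2}{n_0}\le B .$$
By \eqref{boot}, the supposed bound then holds for $j=n$ as well. By induction, $R_n\le C\log n$ for $n_0\le n\le n_1$.

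Now sum \eqref{step} from a fixed $n\ge n_0$ to $n_1$, and use \eqref{sumin}:
$$\Theta_{n_1}^-+\Gamma_-\log N=\Theta_n^-+\Gamma_-\log n+C_-+O(n^{-1}\log^2n)+o(1).$$
For fixed $n$, the sequence $g_n$ converges in norm as $N\to\infty$, and $D_nV^-$ converges pointwise under the bound \eqref{DV}. So $\Theta_n^-$ has a limit that depends only on the critical system. Letting $N\to\infty$ and then $n\to\infty$, we conclude that
\begin{equation}\label{tau1}
\Theta_{n_1}^-+\Gamma_-\log N\to\tau_1,
\end{equation}
where $\tau_1\in\mathbb R$ depends only on $m$ and the law of $Y_0$.

\medskip
\noindent{\it Step 2: change of time coordinate.} By \eqref{DU} and Lemma \ref{l:unstable},
\begin{align*}
\Theta_{n_1}^+-\Theta_{n_1}^-=\frac{4\zeta_N\cos^2\nu}{\sigma_{n_1}^2}\langle g_{n_1},U\rangle
&=\frac{N(\omega^2-\nu^2)}{2\nu^2}+\frac\kappa3Nc_{n_1}+o(1)\\
&=N-\frac\pi\omega+\frac{\pi\kappa}3+o(1).
\end{align*}
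We combine this with \eqref{tuning} and \eqref{tau1}. Since $\Gamma-\Gamma_-=\Gamma_+$,
\begin{equation}\label{middle}
\Theta_{n_1}^+=\Gamma_+\log N+t+\tau_1+\frac{\pi\kappa}3+o(1).
\end{equation}

\medskip
\noindent{\it Step 3: after time $n_1$.} Let $n=N-y>n_1$, and suppose that $R_j\le\sigma_j$ for $n_1\le j<n$. Sum \eqref{step} from $n_1$ to $n$. The term $\Gamma_+\log N$ in \eqref{middle} is cancelled by the sum of the $d_j$, so
$$|\Theta_n^+|\le C\Big(\log y+\sum_{j=n_1}^{n-1}\frac{R_j^2}{(N-j)^2}\Big).$$
Also $y^2\|g_{n_1}\|_{n_1}\le Cy^2N^{-2}\log N\le C\log y$. Lemma \ref{l:linear}(ii) and \eqref{force} now give
$$R_{N-y}\le C_2\Big(\log y+\sum_{j=n_1}^{N-y-1}\frac{R_j^2}{(N-j)^2}\Big).$$
By Step 1, we may take $C_2$ so large that this holds also for $N-y=n_1$. Choose $y_0\ge20$, independent of $N$, such that $4C_2^2\sum_{y\ge y_0}y^{-2}\log^2y\le1$ and $2C_2\log y\le\sigma_{N-y}$ for $y_0\le y\le N-n_1$. A downward induction on $y$ gives
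$$R_{N-y}\le2C_2\log y,\qquad y_0\le y\le N-n_1 .$$
This is the first assertion of the proposition.

Finally, sum \eqref{step} once more, using this bound, \eqref{sumout} and \eqref{middle}. For fixed $y\ge y_0$,
$$\Theta_{N-y}^+=\Gamma_+\log y+t+\tau_1+\frac{\pi\kappa}3+C_++O(y^{-1}\log^2y)+o(1).$$
The second assertion follows, with $\tau_0:=\tau_1+\frac{\pi\kappa}3+C_+$.\qed

\begin{thebibliography}{99}\small

\bibitem{ACHS} A\"{\i}d\'ekon, E., Chen, X., Hu, Y. and Shi, Z. The decay rate of the sustainability probability of critical Derrida--Retaux systems. arXiv:2612.25036.

\bibitem{AHM} Alsmeyer, G., Hu, Y. and Mallein, B. The Derrida--Retaux model on a geometric Galton--Watson tree. arXiv:2502.02991.

\bibitem{Ben} Bennewitz, C. (2001). A proof of the local Borg--Marchenko theorem. {\it Commun. Math. Phys.} {\bf 218}, 131--132.

\bibitem{CDDHLS} Chen, X., Dagard, V., Derrida, B., Hu, Y., Lifshits, M. and Shi, Z. (2021). The Derrida--Retaux conjecture on recursive models. {\it Ann. Probab.} {\bf 49}, 637--670.

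\bibitem{CDDS} Chen, X., Dagard, V., Derrida, B. and Shi, Z. The critical behaviors and the scaling functions of a coalescence equation. arXiv:2001.00853.

\bibitem{CDHLS} Chen, X., Derrida, B., Hu, Y., Lifshits, M. and Shi, Z. (2019). A max-type recursive model: some properties and open questions. In {\it Sojourns in Probability Theory and Statistical Physics III}, Springer.

\bibitem{CEGM} Collet, P., Eckmann, J.-P., Glaser, V. and Martin, A. (1984). Study of the iterations of a mapping associated to a spin-glass model. {\it Commun. Math. Phys.} {\bf 94}, 353--370.

\bibitem{DR} Derrida, B. and Retaux, M. (2014). The depinning transition in presence of disorder: a toy model. {\it J. Stat. Phys.} {\bf 156}, 268--290.

\bibitem{Dou} Douady, A. (1994). Does a Julia set depend continuously on the polynomial? {\it Proc. Sympos. Appl. Math.} {\bf 49}, 91--138.

\bibitem{HMP} Hu, Y., Mallein, B. and Pain, M. (2020). An exactly solvable continuous-time Derrida--Retaux model. {\it Commun. Math. Phys.} {\bf 375}, 605--651.

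\bibitem{Lyu} Lyu, Y. Near-critical asymptotics and duality in the generalized Derrida--Retaux model. arXiv:2612.43589.

\end{thebibliography}

\end{document}
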